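\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newcommand{\ep}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}
\title[Dispersive equations of arbitrary odd order]
{The initial value problem for nonlinear dispersive equations of
arbitrary odd order on the line and the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35Q53; Secondary 35G25, 35A01, 35R25}
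\keywords{Higher-order KdV equation, gauge transformation, energy method,
nonexistence}

\begin{abstract}
We determine which real scalar equations
$u_t=F(u,\p_xu,\dots,\p_x^{2j+1}u)$ with nondegenerate leading term are
locally well-posed in unweighted Sobolev spaces of high order. The order is
arbitrary, the equation may be fully nonlinear, and the data may be large.
On the line, when the linear part is dispersive, the only obstructions are
the monomials $u\,\p_x^ku$ with $k$ even and $k>j$. If one of them is
present, generic data admit no solution. On the circle the obstructions are
$j$ explicit integrals. The proof uses a gauge transformation built from a
primitive of the Sobolev density of the solution, followed by a finite chain
of corrections.
\end{abstract}
\maketitle

\section{Introduction}
Let $m=2j+1\geqslant3$ be an odd integer, let $X$ be $\RR$ or
$\TT=\RR/\mathbb{Z}$, and write $\p=\p_x$. We study the initial value problem
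\begin{alignat}{2}
u_t&=F(u,\p u,\dots,\p^mu)&\quad\text{in}\quad&\RR\times X,\label{pde}\\
u(0,x)&=u_0(x)&\quad\text{in}\quad&X\label{data}
\end{alignat}
for a real-valued function $u$. Here $F(z_0,\dots,z_m)$ is a smooth real
function on $\RR^{m+1}$. We put $F_k=\p F/\p z_k$ and
$F_{0k}=\p^2F/\p z_0\p z_k$, and assume throughout that
$$
F(0)=0,\qquad F_m>0 .
$$
The case $F_m<0$ reduces to this one by reflecting $x$. The right hand side of
\eqref{pde} is abbreviated to $F[u]$. Its linearization at $u$ is
\begin{equation}\label{L}
L=\sum_{k=0}^ma_k\p^k,\qquad a_k=F_k[u],\qquad a=a_m .
\end{equation}

The Korteweg--de Vries equation, the fifth-order models of water waves and
the equations of the KdV hierarchy are of this form. After rescaling, the
KdV hierarchy belongs to the class
\begin{equation}\label{kpv}
u_t=\p^{2j+1}u+P(u,\p u,\dots,\p^{2j}u),
\end{equation}
where $P$ is a polynomial with no constant or linear part. Kenig, Ponce and
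Vega \cite{KPV} proved that every equation \eqref{kpv} is locally well-posed
in weighted Sobolev spaces on $\RR$. This leaves the question of which of them
are well-posed in $H^s$ itself, on the line or on the circle.

We recall what is known about this question. On the line, Pilod \cite{Pilod}
showed for quadratic equations that a term $u\,\p^ku$ with $k>j$ prevents the
solution map from being $C^2$ on any $H^s$. This excludes iteration but does
not decide well-posedness. Indeed Ponce \cite{Ponce} and Kwon \cite{Kwon}
solved fifth-order equations containing $u\,\p^3u$, and Kenig and Pilod
\cite{KP} treated equations of all orders modeled on the KdV hierarchy. For
$m=3$, Harrop-Griffiths \cite{HG} solved \eqref{kpv} in $H^s(\RR)$ when $P$
has no term $u\,\p^2u$; see \cite{CCW} for recent work on second-order
derivative nonlinearities. Sufficient conditions for quasilinear and fully
nonlinear third-order equations are given in \cite{CKS}, \cite{AW} and
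\cite{AAW}.

On the circle, Tsugawa \cite{Tsugawa} classified fifth-order semilinear
equations with polynomial nonlinearities in $u,\dots,\p^3u$: each is either
well-posed or has a hidden parabolic term. Third-order fully nonlinear
equations are classified in \cite{RT}, and fourth-order systems are studied
under structural conditions in \cite{Onodera2}. For semilinear Schr\"odinger
equations on the line, a necessary and sufficient condition was recently
found by Kondo and Okamoto \cite{KO}. To our knowledge no such condition has
been available for \eqref{kpv} of general order on either domain. The purpose
of this paper is to give one for the whole class \eqref{pde}.

\begin{definition}
An \emph{$H^s$-solution} on a compact interval $I\ni0$ is a function
$u\in L^\infty(I;H^s(X))$ with $u(t)=u_0+\int_0^tF[u]\,dt'$. The problem
\eqref{pde}--\eqref{data} is \emph{locally well-posed in $H^s(X)$} if for
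each ball of $H^s(X)$ there is $T>0$ with the following properties. Every
$u_0$ in the ball has exactly one $H^s$-solution on $[-T,T]$, and
$u_0\mapsto u$ is continuous from the ball to $C([-T,T];H^s(X))$.
\end{definition}

In the next statements $s_0$ is an integer depending only on $m$, and $s$ is
any real number with $s\geqslant s_0$.

\begin{theorem}\label{thm:R}
The problem \eqref{pde}--\eqref{data} is locally well-posed in $H^s(\RR)$ if
and only if
\begin{alignat}{2}
F_k(0)&=0&\quad&\text{for all even $k$ with $2\leqslant k\leqslant2j$},
\tag{A}\label{A}\\
F_{0k}(0)&=0&\quad&\text{for all even $k$ with $j<k\leqslant2j$}.
\tag{B}\label{B}
\end{alignat}
If \eqref{A} holds and \eqref{B} fails, then for $u_0$ in a residual subset of
$H^s(\RR)$ there is no $H^s$-solution on $[0,T]$ or on $[-T,0]$, for any
$T>0$. If \eqref{A} fails, the same is true for at least one of the two
directions of time.
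\end{theorem}

Thus \eqref{kpv} is locally well-posed in $H^s(\RR)$ exactly when $P$ contains
no monomial $u\,\p^ku$ with $k$ even and $k>j$.

For $u\in C^\infty(\TT)$, let $\operatorname{res}L^{k/m}$ be the coefficient
of $\p^{-1}$ in the formal power $L^{k/m}$ (see Section~\ref{sec:pre}), and set
$$
J_0[u]=\int_\TT\frac{a_{m-1}}{a}\,dx,\qquad
J_i[u]=\int_\TT\operatorname{res}L^{2i/m}\,dx\quad(1\leqslant i\leqslant j-1).
$$
The integrands are smooth functions of finitely many derivatives of $u$. For
example, if $m=7$, $a=1$ and $a_6=0$, then $J_1=\frac27\int a_4\,dx$ and
$J_2=\frac47\int(a_2-\frac37a_4a_5)\,dx$.

\begin{theorem}\label{thm:T}
The problem \eqref{pde}--\eqref{data} is locally well-posed in $H^s(\TT)$ if
and only if
\begin{equation}\tag{C}\label{C}
J_0[u]=\dots=J_{j-1}[u]=0\quad\text{for all }u\in C^\infty(\TT).
\end{equation}
If \eqref{C} fails, let $i$ be the least index with $J_i\not\equiv0$, and let
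$u_0\in H^s(\TT)\setminus C^\infty(\TT)$. Then for every $T>0$ there is no
$H^s$-solution on $[0,T]$ when $(-1)^{j-i}J_i[u_0]>0$, and none on $[-T,0]$
when $(-1)^{j-i}J_i[u_0]<0$.
\end{theorem}

\begin{corollary}\label{cor}
{\rm(i)} Local well-posedness in $H^s(\TT)$ implies local well-posedness in
$H^s(\RR)$.

{\rm(ii)} Let $H\in C^\infty(\RR^{j+1})$, and suppose that $\p^2H/\p z_j^2$
never vanishes. Then the Hamiltonian equation
$u_t=\p\,\frac{\delta}{\delta u}\int H(u,\dots,\p^ju)\,dx$ is locally
well-posed in $H^s(\RR)$ and in $H^s(\TT)$.

{\rm(iii)} Let $1\leqslant k\leqslant2j$. The equation
$u_t=\p^{2j+1}u+u\,\p^ku$ is locally well-posed in $H^s(\RR)$ if and only if
$k$ is odd or $k\leqslant j$, and in $H^s(\TT)$ if and only if $k$ is odd.
\end{corollary}

We do not optimize $s_0$, and we do not improve the regularity thresholds
known for particular equations.

Our starting point is the gauge transformation of Onodera \cite{Onodera1},
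who credits its linear form to Tarama (see also \cite{Tarama}). To solve a
third-order flow into an almost Hermitian manifold, he multiplies the highest
derivative by $\exp(-c\int_{-\infty}^x|u_x|^2dy)$. This factor is bounded,
and it creates dissipation of density $|u_x|^2$, which dominates a first-order
term with coefficient $O(|u_x|)$. No spatial weight is needed.

For order $2j+1$ we use the factor
\begin{equation}\label{gauge}
\exp\Bigl(\frac{(-1)^j}{m}\int_0^x\frac{h}{a}\,dy\Bigr),\qquad
h=\sum_{k=0}^{m+2}(\p^ku)^2 .
\end{equation}
It gains $j$ derivatives with density $h$, and so controls $u\,\p^k$ for
$k\leqslant j$. Terms of higher order cannot be dominated and have to be
removed. We remove them one order at a time by adding corrections to the
energy, as in \cite{Kwon}, \cite{KP} and \cite{Tsugawa}. Each correction
solves a first-order differential equation in $x$. On the line these equations
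have bounded solutions because their right hand sides lie in an ideal of
functions with bounded primitives. On the circle they have solvability
conditions, which we identify with the $J_i$ by Adler's trace \cite{Adler}.
The use of $L^{k/m}$ and its residues is borrowed from the symmetry approach
to integrability \cite{MSS}, where the same densities obstruct conservation
laws.

The threshold in \eqref{B} has a simple explanation. A wave of frequency
$\lambda$ travels a distance of order $\lambda^{2j}$ in unit time. For even
$k$, the term $u\,\p^k$ multiplies its amplitude by
$\exp(c\lambda^{k-2j}\int u\,dx)$, and for $u\in L^2$ the integral over the
path can be nearly as large as $\lambda^j$. To prove nonexistence we follow
the principle, used in \cite{Tsugawa}, that a solution of a backward parabolic
problem must start from data with extra regularity.

The paper is organized as follows. Section~\ref{sec:pre} collects
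preliminaries. Approximate solutions are constructed in
Section~\ref{sec:par} and estimated in Section~\ref{sec:energy}. We prove the
sufficiency of our conditions in Section~\ref{sec:suf}, and their necessity and
Corollary~\ref{cor} in Section~\ref{sec:nec}. The Appendix derives the equation
satisfied by high derivatives of a solution.

\section{Preliminaries}\label{sec:pre}
We write $\|\cdot\|_\sigma$ for the norm of $H^\sigma(X)$, and we fix
$$
n=m+2 .
$$
The substitution $u(t,x)\mapsto u(-t,-x)$ preserves our class of equations and
changes the signs of the even coefficients of $L$ and of all $J_i$. It
preserves \eqref{A}, \eqref{B} and \eqref{C}. We may therefore work with
$t\geqslant0$.

A \emph{differential function of order $\leqslant k$} is an expression
$G[u]=G(u,\dots,\p^ku)$ with $G$ smooth. If $G[0]=0$, Moser's inequality gives
\begin{equation}\label{moser}
\|G[u]\|_\sigma\leqslant C(\|u\|_{C_b^k})\|u\|_{\sigma+k}
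\qquad(\sigma\geqslant0).
\end{equation}
An $H^s$-solution is Lipschitz with values in $H^{s-m}$, is weakly continuous
in $H^s$, and belongs to $C^1(I;H^{s-2m})$.

Integration by parts and induction on $k$ give
\begin{equation}\label{ibp}
\int f\,\p^\nu v\,\p^{\nu+k}v\,dx
=\sum_{0\leqslant2l\leqslant k}c_{k,l}\int(\p^{k-2l}f)(\p^{\nu+l}v)^2dx,
\end{equation}
with universal constants satisfying $c_{2l,l}=(-1)^l$ and
$c_{2l+1,l}=(-1)^{l+1}(2l+1)/2$.

On the line our gauges will lie in the first of the following spaces. For
$N\geqslant2$ put
$$
\cA^N=H^N+\{g\in L^\infty:\ g_x\in W^{N,1}\},\qquad
\cD^N=\p H^{N+1}+W^{N+1,1},
$$
with the usual norms of sums of Banach spaces.

\begin{lemma}\label{lem:ideal}
$\cA^N$ is a Banach algebra, and $\cD^N\subset\cA^N\subset C_b^{N-1}$. The
following maps are bounded: $\p:\cA^{N+1}\to\cD^N$, the primitive
$\int_0^x:\cD^N\to\cA^{N+1}$, and the product $\cA^N\times\cD^N\to\cD^{N-1}$.
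\end{lemma}

\begin{proof}
All statements but the last follow from the Leibniz rule and
$W^{1,1}\subset L^2\cap L^\infty$. For the last, let $g=g_1+g_2$ and $f=p_x+q$
be decompositions as in the definitions. Then
$$
gf=(g_2p)_x+\bigl(g_1p_x-g_{2,x}\,p+gq\bigr).
$$
Here $g_2p\in H^N$, and each term in the parentheses belongs to $W^{N,1}$.
\end{proof}

We use the following convention on regularity. Our arguments concerning the
linear operator $L$ take place in Sobolev spaces of order at most $n+m+1$.
They consist of a number of steps depending only on $m$, each of which costs a
number of derivatives of the coefficients depending only on $m$. Hence there is
an integer $N_0=N_0(m)\geqslant3m$ such that all of them are valid for
$u\in C^1(I;H^{N_0})$. We set $s_0=N_0+2m$. We drop the index $N$, and write
$\cA$ and $\cD$ for $C^1(I;\cA^N)$ and $C^1(I;\cD^N)$.

With this convention, $\cA$ is an algebra stable under $\exp$, and $\cD$ is an
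ideal of $\cA$. The $x$-derivatives of elements of $\cA$ lie in $\cD$, and the
primitives of elements of $\cD$ lie in $\cA$. All $a_k$ and all real powers of
$a$ belong to $\cA$. By Taylor's formula,
\begin{equation}\label{taylor}
a_k-F_k(0)-F_{0k}(0)u\in\cD,
\end{equation}
because the remaining linear terms are derivatives and the quadratic remainder
is integrable together with its derivatives. The corresponding norms are
bounded in terms of $F$ and $\|u\|_{C^1(I;H^{N_0})}$.

Next we recall formal series $\sum_{k\leqslant q}b_k(x)\p^k$ with smooth
coefficients; see \cite{Adler} and \cite{Dickey}. They are multiplied by the
rule $\p^k\circ b=\sum_{i\geqslant0}\binom ki(\p^ib)\p^{k-i}$, and
$(b\p^k)^*=(-\p)^k\circ b$. A series with nowhere vanishing leading
coefficient is invertible. A series $L=a\p^m+\cdots$ with $a>0$ has a unique
$m$-th root $L^{1/m}=a^{1/m}\p+\cdots$, whose coefficients are found
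recursively without integration. On $\TT$ the functional
$\Tr Y=\int\operatorname{res}Y\,dx$ satisfies $\Tr(YZ)=\Tr(ZY)$ and
$\Tr Y^*=-\Tr Y$.

\begin{lemma}\label{lem:formal}
Let $L=a\p^m+\cdots$ with $a>0$, and let $k\geqslant1$.

{\rm(i)} If $\tilde L-L=b\p^q+\cdots$ with $q<m$, then
$$
\tilde L^{k/m}-L^{k/m}=\tfrac km\,a^{k/m-1}b\,\p^{q+k-m}+\cdots .
$$

{\rm(ii)} If $X=\TT$, $k$ is even and $S$ has nowhere vanishing leading
coefficient, then $\Tr(-S^{-1}L^*S)^{k/m}=-\Tr L^{k/m}$.
\end{lemma}

\begin{proof}
Let $Y=\tilde L^{1/m}-L^{1/m}$ have leading term $y\p^r$. The telescoping sum
$$
\tilde L^{k/m}-L^{k/m}=\sum_{i=0}^{k-1}\tilde L^{i/m}\,Y\,L^{(k-1-i)/m}
$$
has leading term $ka^{(k-1)/m}y\,\p^{r+k-1}$. Comparison with the case $k=m$
gives (i). Since $m$ is odd, the root of $-S^{-1}L^*S$ is
$-S^{-1}(L^{1/m})^*S$. Its $k$-th power is $S^{-1}(L^{k/m})^*S$, which gives
(ii).
\end{proof}

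\section{Parabolic Regularization}\label{sec:par}
Let $\cP=(-\p^2)^{j+1}$ and $\ep\in(0,1)$. We approximate our problem by
\begin{equation}\label{reg}
u_t=-\ep\cP u+F[u],\qquad u(0)=u_0 .
\end{equation}

\begin{proposition}\label{prop:reg}
For $u_0\in H^\infty(X)$, the problem \eqref{reg} has a maximal solution
$u^\ep\in C^1([0,T_\ep);H^\infty(X))$. If $T_\ep<\infty$, then
$\|u^\ep(t)\|_{m+1}$ is unbounded.
\end{proposition}

\begin{proof}
For $0<t\leqslant1$ the operator $e^{-\ep t\cP}$ maps $H^{\sigma-m}$ to
$H^\sigma$ with norm at most $C_\ep t^{-m/(m+1)}$, which is integrable in $t$.
For $\sigma\geqslant m+1$ the map $F:H^\sigma\to H^{\sigma-m}$ is Lipschitz on
bounded sets. The Duhamel equation is therefore solved by contraction in
$C([0,T];H^\sigma)$, with $T$ depending on $\ep$ and $\|u_0\|_\sigma$. By
\eqref{moser} and Gronwall's lemma with an integrable kernel, every $H^\sigma$
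norm remains bounded on a bounded interval on which the $H^{m+1}$ norm does.
\end{proof}

\section{Gauged Energy Estimates}\label{sec:energy}
The goal of this section is a bound independent of $\ep$.

\begin{lemma}\label{lem:uniform}
Assume \eqref{A} and \eqref{B} if $X=\RR$, and \eqref{C} if $X=\TT$. For each
$M>0$ there is $T>0$ such that, if $u_0\in H^\infty$ and
$\|u_0\|_{s_0}\leqslant M$, then $T_\ep>T$ and
\begin{equation}\label{tame}
\sup_{[0,T]}\|u^\ep\|_\sigma\leqslant
C(\sigma,M,\|u_0\|_{\sigma-1})\,\|u_0\|_\sigma
\end{equation}
for all $\ep\in(0,1)$ and all integers $\sigma\geqslant s_0$.
\end{lemma}

We first study the operator \eqref{L} for an arbitrary $u\in C^1(I;H^{N_0})$,
which need not solve any equation.

\begin{definition}
An \emph{energy} is a time-dependent bilinear form
$$
E(v,w)=\sum_{i=0}^{j-1}\int g_i\,\p^{n-i}v\,\p^{n-i}w\,dx+K\int vw\,dx,
$$
where $g_i\in C^1(I;C_b^{2n+2m})$, $\inf g_0>0$, and the constant $K$ is so
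large that $E(v,v)$ is equivalent to $\|v\|_n^2$.
\end{definition}

Such a $K$ exists by interpolation. If $v$ is Lipschitz in $t$ with values in
$H^n$, then
\begin{equation}\label{dE}
\frac{d}{dt}E(v,v)=2E(v,v_t)+O(\|v\|_n^2)\quad\text{a.e.}
\end{equation}
Since $n\geqslant m$, the term containing $K$ contributes $O(\|v\|_n^2)$ to
$E(v,Lv)$. For the other terms, let $\nu\leqslant n$ and $v\in H^{n+m}$. The
Leibniz rule and \eqref{ibp} give
\begin{equation}\label{Bnu}
B_\nu(g):=2\int g\,\p^\nu v\,\p^\nu(Lv)\,dx
=\sum_{r=0}^{\nu+j}\int d_r\,(\p^rv)^2dx .
\end{equation}
Each $d_r$ is a linear combination of products $\p^\alpha g\,\p^\beta a_k$.
The only product without a derivative in $d_{\nu+l}$ is $2(-1)^lg\,a_{2l}$.
The top coefficient is
$$
d_{\nu+j}=\Lambda_\nu g:=(-1)^{j+1}\{m(ga)_x-2g(\nu a_x+a_{m-1})\}.
$$
For any function $\phi$, put $\mu_\nu=a^{2\nu/m-1}e^{2\phi/m}$. Then
\begin{equation}\label{Lambda}
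\Lambda_\nu g=(-1)^{j+1}m\,a\mu_\nu\,(g/\mu_\nu)_x
+2(-1)^j(a_{m-1}-a\phi_x)\,g .
\end{equation}
These formulas apply to every differential operator with leading term $a\p^m$.

\begin{lemma}[The gauge on the line]\label{lem:gR}
Let $L_0=a\p^m+\sum_{k<m}b_k\p^k$, where all $b_k\in\cA$ and
$b_2,b_4,\dots,b_{2j}\in\cD$. For every $h\in\cD$ there is an energy such that
$$
2E(v,L_0v)=-\sum_{l=1}^j\int g_0h\,(\p^{n+l}v)^2dx+O(\|v\|_n^2).
$$
\end{lemma}

\begin{proof}
We use \eqref{Bnu} and \eqref{Lambda} for $L_0$, with
$\phi=\int_0^xb_{m-1}/a\,dy\in\cA$. The last term of \eqref{Lambda} vanishes,
and $\mu_\nu^{\pm1}\in\cA$. Set
$$
g_0=\mu_n\exp\Bigl(\frac{(-1)^j}{m}\int_0^x\frac ha\,dy\Bigr).
$$
Then $g_0^{\pm1}\in\cA$, $g_0>0$ and $\Lambda_ng_0=-g_0h$.

Let $1\leqslant i\leqslant j-1$. Suppose that $g_0,\dots,g_{i-1}\in\cA$ have
been chosen so that in $\sum_{k<i}B_{n-k}(g_k)$ the coefficient of
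$(\p^{n+l}v)^2$ is $-g_0h$ for $j-i<l\leqslant j$. Let $d$ be the coefficient
for $l=j-i$. Each product occurring in $d$ contains either a derivative of an
element of $\cA$ or one of $b_2,\dots,b_{2j}$. Hence $d\in\cD$, and
$$
g_i=\frac{(-1)^j}{m}\,\mu_{n-i}\int_0^x\frac{d+g_0h}{a\mu_{n-i}}\,dy
$$
belongs to $\cA$. It satisfies $\Lambda_{n-i}g_i=-d-g_0h$. Adding
$B_{n-i}(g_i)$ thus replaces $d$ by $-g_0h$ and leaves the higher coefficients
unchanged. After the step $i=j-1$, the remaining terms have bounded
coefficients and at most $n$ derivatives on $v$.
\end{proof}

\begin{lemma}[The gauge on the circle]\label{lem:gT}
Let $X=\TT$ and $0\leqslant i\leqslant j$, and suppose that $J_k\equiv0$ for
all $k<i$. If $i=j$, there is an energy with $E(v,Lv)=O(\|v\|_n^2)$. If $i<j$
and $l=j-i$, there are an energy and a continuous function $e>0$ on
$I\times\TT$ such that
$$
2E(v,Lv)=(-1)^lJ_i[u]\int e\,(\p^{n+l}v)^2dx+O(\|v\|_{n+l-1}^2).
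$$
\end{lemma}

\begin{proof}
Take the periodic function $\phi=\int_0^x(a_{m-1}/a-J_0[u])\,dy$ and
$g_0=\mu_n$. By \eqref{Lambda}, $\Lambda_ng_0=2(-1)^jJ_0[u]\,ag_0$. This proves
the case $i=0$, and shows that the top coefficient vanishes if $J_0\equiv0$.

Let $1\leqslant i\leqslant j-1$ and $l=j-i$, and suppose inductively that
$$
\sum_{k<i}B_{n-k}(g_k)=\sum_{r\leqslant n+l}\int d_r(\p^rv)^2dx .
$$
Put $d=d_{n+l}$ and
$$
\kappa(t)=\int_\TT\frac{d}{a\mu_{n-i}}\,dx,\qquad
g_i=\frac{(-1)^j}{m}\,\mu_{n-i}\int_0^x
\Bigl(\frac{d}{a\mu_{n-i}}-\kappa\Bigr)dy .
$$
Then $g_i$ is periodic, and adding $B_{n-i}(g_i)$ replaces $d$ by
$\kappa a\mu_{n-i}$. We claim that
\begin{equation}\label{kappa}
\kappa=(-1)^l\,\frac mi\,J_i[u].
\end{equation}
This gives the assertion for $i$. If $J_i\equiv0$, it also gives the induction
hypothesis for $i+1$, and so finally the case $i=j$.

By density it suffices to prove \eqref{kappa} at a fixed time for smooth $u$.
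Let $S=\sum_{k<i}(-\p)^{n-k}g_k\p^{n-k}$. A symmetric operator is determined by
its quadratic form, so
$$
SL+L^*S=\sum_{r\leqslant n+l}(-\p)^rd_r\p^r .
$$
Therefore $-S^{-1}L^*S=L-(-1)^l(d/g_0)\p^{2l}+\cdots$. We apply both parts of
Lemma~\ref{lem:formal} with $k=2i$. Since $2l+2i-m=-1$, we obtain
$$
-J_i[u]=J_i[u]-(-1)^l\frac{2i}{m}\int_\TT a^{2i/m-1}\frac{d}{g_0}\,dx .
$$
The last integral equals $\kappa$, because $\mu_{n-i}=g_0a^{-2i/m}$. This
proves \eqref{kappa}.
\end{proof}

\begin{proposition}\label{prop:lin}
Under the assumptions of Lemma~\ref{lem:uniform}, for each
$u\in C^1(I;H^{N_0})$ there is an energy such that
\begin{equation}\label{lin}
E(v,Lv)\leqslant C\|v\|_n^2\qquad(v\in H^{n+m}).
\end{equation}
The constant $C$ and the bounds in the definition of an energy depend only on
$F$ and on a bound for $\|u\|_{C^1(I;H^{N_0})}$.
\end{proposition}

\begin{proof}
On $\TT$ this is Lemma~\ref{lem:gT} with $i=j$. On $\RR$ write $L=L_0+L_1$ with
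$$
L_1=u\sum_{2\leqslant k\leqslant j,\ k\text{ even}}F_{0k}(0)\,\p^k .
$$
By \eqref{A}, \eqref{B} and \eqref{taylor}, Lemma~\ref{lem:gR} applies to
$L_0$. We choose $h\in\cD$ as in \eqref{gauge}. For $\nu\leqslant n$ we have
$|\p^\nu L_1v|\leqslant Ch^{1/2}\sum_{r\leqslant n+j}|\p^rv|$. Consequently
$$
2E(v,Lv)\leqslant\sum_{l=1}^j\Bigl(-c\|h^{1/2}\p^{n+l}v\|_0^2
+C\|v\|_n\|h^{1/2}\p^{n+l}v\|_0\Bigr)+C\|v\|_n^2,
$$
and \eqref{lin} follows from Young's inequality.
\end{proof}

The same energy can be used at every level of regularity, by means of the next
lemma. It is proved in the Appendix and does not use \eqref{A}, \eqref{B} or
\eqref{C}.

\begin{lemma}\label{lem:V}
For each integer $p\geqslant3m$ there are differential functions $W$, $R$ and
$\tilde R$ of orders at most $p-1$, $p$ and $p+m$ respectively, all vanishing
at $u=0$, with the following property. If $u$ solves \eqref{reg} with
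$\ep\geqslant0$, then $V=a^{p/m}(\p^pu+W[u])$ satisfies
\begin{equation}\label{Veq}
V_t=LV+R[u]-\ep(\cP V+\tilde R[u]).
\end{equation}
\end{lemma}

From \eqref{moser}, the product estimate and interpolation we get
\begin{equation}\label{equiv}
C^{-1}\|u\|_{p+k}\leqslant\|V\|_k+\|u\|_0\leqslant C\|u\|_{p+k}
\qquad(k\geqslant0),
\end{equation}
where $C$ depends on $u$ only through $\|u\|_{C_b^p}$.

\begin{proof}[Proof of Lemma~\ref{lem:uniform}]
Write $u=u^\ep$ and take $p=\sigma-n$. Suppose that
$\|u\|_{\sigma-1}\leqslant M'$ on an interval $[0,\tau]$ with
$\tau\leqslant1$. In this paragraph constants may depend on $\sigma$ and $M'$.
By \eqref{reg} the norm of $u$ in $C^1([0,\tau];H^{N_0})$ is bounded. So is its
$C_b^{p+m}$ norm, since $p+m=\sigma-2$. Let $E$ be given by
Proposition~\ref{prop:lin}. By \eqref{moser},
$\|R[u]\|_n\leqslant C\|u\|_\sigma$. Integration by parts, \eqref{moser} and
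\eqref{equiv} give
\begin{align*}
E(V,\cP V)&\geqslant c\|V\|_{n+j+1}^2-C\|V\|_n^2,\\
|E(V,\tilde R[u])|&\leqslant C\|V\|_{n+j+1}\|\tilde R[u]\|_{n-j-1}\\
&\leqslant C\|V\|_{n+j+1}\bigl(\|V\|_{n+j}+\|u\|_0\bigr).
\end{align*}
Hence $E(V,\cP V+\tilde R[u])\geqslant-C\|u\|_\sigma^2$ by interpolation. Now
\eqref{dE}, \eqref{lin} and \eqref{Veq} yield
$$
\frac{d}{dt}\bigl(E(V,V)+\|u\|_0^2\bigr)\leqslant C\|u\|_\sigma^2 .
$$
The quantity in parentheses is equivalent to $\|u\|_\sigma^2$. Thus
\begin{equation}\label{apriori}
\sup_{[0,\tau]}\|u\|_\sigma\leqslant C(\sigma,M')\|u_0\|_\sigma .
\end{equation}

Take $\sigma=s_0$ and $M'=2M$. As long as $\|u\|_{s_0-1}\leqslant2M$ and
$t\leqslant1$, \eqref{apriori} bounds $\|u\|_{s_0}$ and $\|u_t\|_0$ by $C(M)$.
Interpolation gives $\|u(t)-u_0\|_{s_0-1}\leqslant C(M)t^{1/s_0}$. By continuity
and Proposition~\ref{prop:reg}, the solution exists and satisfies
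$\|u\|_{s_0-1}\leqslant2M$ up to a time $T(M)>0$. Finally \eqref{tame} follows
from \eqref{apriori} by induction on $\sigma$.
\end{proof}

\section{Proof of Theorems \ref{thm:R} and \ref{thm:T}: Sufficiency}
\label{sec:suf}
Assume \eqref{A} and \eqref{B} on $\RR$, or \eqref{C} on $\TT$. Let
$\|u_0\|_s\leqslant M$, and let $T$ be given by Lemma~\ref{lem:uniform}.

\begin{proof}[Proof of existence for smooth data]
If $u_0\in H^\infty$, the family $u^\ep$ is bounded in $C^1([0,T];H^\sigma)$ for
every $\sigma$. Along a sequence $\ep\to0$ it converges locally uniformly with
all its $x$-derivatives. The limit solves \eqref{pde}--\eqref{data} and
satisfies \eqref{tame}. By the equation it belongs to $C([0,T];H^\infty)$.
\end{proof}

\begin{proof}[Proof of uniqueness]
Let $u$ and $\tilde u$ be $H^{s_0}$-solutions, let $w=\tilde u-u$, and let $L$
be the linearization at $u$. Then $w_t=Lw+Q$, where $Q$ is a sum of products
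$\p^\alpha w\,\p^\beta w$ with $\alpha,\beta\leqslant m$, multiplied by smooth
functions of the derivatives of $u$ and $\tilde u$ of order $\leqslant m$.
Since $m<n$ and $n+m\leqslant s_0$,
$$
\|Q\|_n\leqslant C\|w\|_{C_b^m}\|w\|_{n+m}\leqslant C\|w\|_n .
$$
Proposition~\ref{prop:lin} and \eqref{dE} give
\begin{equation}\label{diff}
\sup_{[0,T]}\|\tilde u-u\|_n\leqslant C\|\tilde u(0)-u(0)\|_n,
\end{equation}
with $C$ depending on the $L^\infty(0,T;H^{s_0})$ norms of the two solutions.
\end{proof}

\begin{proof}[Proof of existence and continuity in $H^s$]
We use the frequency envelope form \cite{IT} of the Bona--Smith argument. Let
$\sigma=\lfloor s\rfloor+1$ and $\delta=(\sigma-s)/2$. Let $\pi_k$ be the
Fourier projection onto $|\xi|\leqslant2^k$, let $\Delta_0=\pi_0$ and
$\Delta_k=\pi_k-\pi_{k-1}$, and put
$$
c_k=\sum_{i\geqslant0}2^{-\delta|k-i|}\|\Delta_iu_0\|_s .
$$
The map $u_0\mapsto(c_k)$ is continuous from $H^s$ to $\ell^2$. Let $u^k$ be
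the solution with data $\pi_ku_0$, and let $w^k=u^{k+1}-u^k$. By \eqref{tame}
and \eqref{diff}, uniformly on $[0,T]$,
$$
\|w^k\|_\sigma\leqslant C2^{(\sigma-s)k}c_k,\qquad
\|w^k\|_n\leqslant C2^{(n-s)k}c_k .
$$
Hence $\|\Delta_iw^k\|_s\leqslant C2^{-\delta|i-k|}c_k$. By Young's inequality
for sequences, $u^k$ converges in $C([0,T];H^s)$ to a solution $u$ with data
$u_0$, and
$$
\sup_{[0,T]}\|u-u^k\|_s^2\leqslant C\sum_{i\geqslant k}c_i^2 .
$$
The right hand side tends to zero uniformly along any convergent sequence of
data. For fixed $k$, the map $u_0\mapsto u^k\in C([0,T];H^s)$ is continuous, by
interpolation between \eqref{tame} and \eqref{diff}. Therefore $u_0\mapsto u$
is continuous.
\end{proof}

\section{Proof of Theorems \ref{thm:R} and \ref{thm:T}: Necessity}
\label{sec:nec}
We first show that a reversed energy inequality forces extra regularity. For
$\gamma\geqslant0$ put $\beta(x)=(1+x^2)^{-\gamma/2}$. On $\TT$ we allow only
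$\gamma=0$, that is, $\beta=1$.

\begin{proposition}\label{prop:gain}
Let $u$ be an $H^s$-solution on $[0,T]$, where $s\geqslant s_0$. Let
$1\leqslant l\leqslant j$ and $2l-2j\gamma\geqslant1/2$. Suppose that some
energy satisfies, with $c>0$,
\begin{equation}\label{anti}
E(v,Lv)\geqslant c\int\beta\,(\p^{n+l}v)^2dx-C\|v\|_n^2
\qquad(v\in H^{n+m})
\end{equation}
on $[0,T]$. Then for each $T'<T$ the family $\{u(t)\}_{0\leqslant t\leqslant T'}$
is bounded in $H^{s+1/40}_{\mathrm{loc}}(X)$.
\end{proposition}

\begin{proof}
Take $p=\lfloor s\rfloor-n$ and $r=s-p\in[n,n+1)$. By Lemma~\ref{lem:V} and
\eqref{moser}, $V_t=LV+R$ with $V$ and $R$ bounded in $H^r$. Since
$\p^pu=a^{-p/m}V-W[u]$ and $W[u]$ is bounded in $H^{r+1}$, it suffices to bound
$V(t)$ in $H^{r+1/40}_{\mathrm{loc}}$.

\emph{Step 1: a frequency localization commuting with $L$.}
For $0\leqslant\sigma\leqslant n+1$ and large $\lambda$ we have
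\begin{equation}\label{res}
\lambda^m\|w\|_\sigma+\|w\|_{\sigma+m}\leqslant C\|(\lambda^m-L)w\|_\sigma .
\end{equation}
Indeed \eqref{ibp} gives
$$
\|(\lambda^m-a\p^m)w\|_0^2
=\lambda^{2m}\|w\|_0^2+\|a\p^mw\|_0^2+O(\lambda^m\|w\|_j^2),
$$
and the error is at most $C\lambda^{-1}(\lambda^{2m}\|w\|_0^2+\|w\|_m^2)$. The
lower order terms of $L$, and those produced by conjugation with
$(1-\p^2)^{\sigma/2}$, have order $\leqslant m-1$ and are absorbed by
interpolation. The estimate holds uniformly on the segment joining $L$ to
$\p^m$, so $\lambda^m-L:H^{\sigma+m}\to H^\sigma$ is invertible by the method of
continuity. Put
$$
G=\lambda^m(\lambda^m-L)^{-1},\qquad\Pi=G(1-G).
$$
For $0\leqslant k\leqslant m$, \eqref{res} shows that
$G:H^\sigma\to H^{\sigma+k}$ has norm $O(\lambda^k)$. We also have
$1-G=-\lambda^{-m}LG$ and $G_t=\lambda^{-m}GL_tG$. It follows that
\begin{equation}\label{Pi}
\|\Pi w\|_{r+k}\leqslant C\lambda^k\|w\|_r\quad(|k|\leqslant m),\qquad
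\|\Pi_tw\|_n\leqslant C\lambda^{n-r}\|w\|_r .
\end{equation}

\emph{Step 2: decay of the localized solution.}
On $\RR$ let $\chi(x)=\chi_0(x/\lambda^{2j})$, where $\chi_0\in C_c^\infty(\RR)$
equals $1$ near $0$. On $\TT$ let $\chi=1$. Put $z=\lambda^{r-n}\chi\Pi V$.
Since $\Pi$ commutes with $L$,
$$
z_t=Lz+f,\qquad f=\lambda^{r-n}\bigl(\chi\Pi_tV+\chi\Pi R-[L,\chi]\Pi V\bigr).
$$
The commutator $[L,\chi]$ has order $2j$, and its coefficients are
$O(\lambda^{-2j})$ together with their derivatives. Thus \eqref{Pi} gives
\begin{equation}\label{z}
\|f\|_n\leqslant C,\qquad
\|z\|_{n+k}\leqslant C\lambda^k\quad(-j\leqslant k\leqslant m).
\end{equation}
In particular $z$ is Lipschitz in $t$ with values in $H^n$. On the support of
$z$ we have $\beta\geqslant c\lambda^{-2j\gamma}$. By \eqref{dE}, \eqref{anti}
and \eqref{z},
\begin{equation}\label{grow}
\frac{d}{dt}E(z,z)\geqslant c\lambda^{-2j\gamma}\|\p^{n+l}z\|_0^2-C\|z\|_n .
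\end{equation}
As $E(z,z)$ is bounded, $\int_0^T\|z\|_{n+l}^2dt\leqslant C\lambda^{2j\gamma}$.
Moreover
$$
\|z\|_n^2\leqslant\|z\|_{n-l}\|z\|_{n+l}\leqslant C\lambda^{-l}\|z\|_{n+l}.
$$
Hence $\int_0^T\|z\|_n^4dt\leqslant C\lambda^{-1/2}$, and so
$\int_0^T\|z\|_ndt\leqslant C\lambda^{-1/8}$. For
$t_0\leqslant T'\leqslant t\leqslant T$, \eqref{z} and \eqref{grow} give
$$
\|z(t_0)\|_n^2\leqslant C\|z(t)\|_n+C\int_0^T\|z\|_n\,dt' .
$$
Averaging over $t\in[T',T]$, we conclude that
$\|z(t_0)\|_n\leqslant C\lambda^{-1/16}$.

\emph{Step 3: summation over frequencies.}
Let $\delta=1/40$. Since $r+\delta-n\leqslant m/2$, interpolation between the
last bound and $\|z\|_{n+m}\leqslant C\lambda^m$ gives
\begin{equation}\label{piece}
\|\chi\Pi V(t_0)\|_{r+\delta}\leqslant C\lambda^{\delta-1/32}.
\end{equation}
We have $\lambda\p_\lambda G=m\Pi$, and $GV\to V$ in $H^{r-1}$ as
$\lambda\to\infty$. Displaying the parameter, we get
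$$
V=G_{\lambda_0}V+m\int_{\lambda_0}^\infty\Pi_\lambda V\,\frac{d\lambda}{\lambda}.
$$
Given a bounded interval, choose $\lambda_0$ so that $\chi=1$ on it for
$\lambda\geqslant\lambda_0$. The first term is bounded in $H^{r+m}$. By
\eqref{piece}, the integral converges in $H^{r+\delta}$ of that interval,
uniformly in $t_0\leqslant T'$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:T}]
Let $i$ be as in the statement and $l=j-i$. Suppose that $(-1)^lJ_i[u_0]>0$ and
that $u$ is an $H^s$-solution on $[0,T]$. After decreasing $T$ we have
$(-1)^lJ_i[u(t)]\geqslant c>0$. Lemma~\ref{lem:gT} and interpolation give
\eqref{anti} with $\beta=1$. By Proposition~\ref{prop:gain}, $u$ is an
$H^{s+1/40}$-solution on $[0,T']$ for every $T'<T$. Repeating the argument, we
find $u_0\in C^\infty(\TT)$. The opposite sign is treated by reversing $t$ and
$x$. The set $\{J_i\neq0\}$ is open and nonempty in $H^s(\TT)$, so it contains
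nonsmooth functions. Hence \eqref{C} is necessary.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:R}]
Put $b=F_0(0)$. We choose parameters in two cases.

\emph{Case 1: \eqref{A} holds and \eqref{B} fails.} Let $l$ be the largest
index with $F_{0,2l}(0)\neq0$, so that $2l\geqslant j+1$. Take
$\gamma=\frac12+\frac1{4j}$. Then $\beta\in H^\infty$ and
$2l-2j\gamma\geqslant1/2$. Let $\eta$ be any number with
$(-1)^l\eta F_{0,2l}(0)>0$, and set $c_i(t)=\eta e^{bt}F_{0,2i}(0)$.

\emph{Case 2: \eqref{A} fails.} Let $l\geqslant1$ be the largest index with
$F_{2l}(0)\neq0$. Reversing $t$ and $x$ if necessary, we assume
$(-1)^lF_{2l}(0)>0$. Take $\gamma=0$, $\eta=0$ and $c_i=F_{2i}(0)$.

In both cases $(-1)^lc_l>0$. Consider the data
\begin{equation}\label{bad}
u_0=\eta\beta+\varphi,\qquad
\varphi\in H^s\setminus H^{s+1/40}\ \text{with compact support}.
\end{equation}
They are dense in $H^s(\RR)$, since $\eta$ may be arbitrarily small in Case~1.
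Suppose that such a $u_0$ has an $H^s$-solution on $I=[0,T]$.

As in \eqref{taylor}, $F[u]-bu\in C(I;\cD^N)$. The function
$y=u-\eta e^{bt}\beta$ solves $y_t-by=F[u]-bu$ with $y(0)=\varphi\in\cD^N$.
Hence $y\in\cD$. Write
$$
L=L_0+L_1,\qquad L_1=\beta\sum_{i=1}^lc_i\p^{2i}.
$$
By \eqref{taylor}, the even coefficients of $L_0$ of order $\geqslant2$ lie in
$\cD$. Lemma~\ref{lem:gR} with $h=0$ provides an energy with
$E(v,L_0v)=O(\|v\|_n^2)$. Put $Y_k=\int\beta(\p^kv)^2dx$. Every derivative of
$\beta$ is $O(\beta)$, so \eqref{ibp} gives
$$
E(v,L_1v)=(-1)^lc_l\int g_0\beta\,(\p^{n+l}v)^2dx
+O\Bigl(\sum_{k<n+l}Y_k\Bigr).
$$
One integration by parts shows that
$Y_k\leqslant CY_{k-1}^{1/2}(Y_{k+1}^{1/2}+Y_k^{1/2})$ for $k\geqslant1$. It
follows that $Y_k\leqslant\theta Y_{n+l}+C_\theta Y_0$ for $k<n+l$ and every
$\theta>0$. This proves \eqref{anti}. Proposition~\ref{prop:gain} now gives
$u_0\in H^{s+1/40}_{\mathrm{loc}}$, contrary to \eqref{bad}.

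For $k\geqslant1$ let $Z_k$ be the set of data which have a solution on
$[0,1/k]$ with $\sup_t\|u\|_s\leqslant k$. A sequence of such solutions is
uniformly Lipschitz in $H^{s-m}$, so a subsequence converges in
$C([0,1/k];C^m_{\mathrm{loc}})$ to a solution with the same bound. Thus $Z_k$
is closed in $H^s$. It misses the dense set \eqref{bad}, so $\bigcup_kZ_k$ is
meagre. In Case~1 the reversed equation falls under Case~1 again, and the
conclusion holds in both directions of time.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
(i) Evaluate \eqref{C} at a constant function $u$, so that $L$ has constant
coefficients. Suppose that $a_{2l}\neq0$ for some $l\geqslant1$, and take the
largest such $l$. If $l=j$, then $J_0\neq0$. If $l<j$, put $i=j-l$ and compare
$L$ with its odd part, which is skew-adjoint. Lemma~\ref{lem:formal} gives
$J_i=\frac{2i}{m}a^{2i/m-1}a_{2l}\neq0$. Therefore \eqref{C} implies
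$F_{2l}(z_0,0,\dots,0)=0$ for all $z_0$ and $l\geqslant1$, and hence \eqref{A}
and \eqref{B}.

(ii) We may assume $a>0$. Here $L=\p\circ Q$ with $Q$ symmetric of order $2j$.
Thus $a_{m-1}=(j+1)a_x$ and $J_0=0$. Also $L=-\p L^*\p^{-1}$, so $J_i=-J_i$ for
$i\geqslant1$ by Lemma~\ref{lem:formal}(ii). Apply Theorem~\ref{thm:T} and (i).

(iii) The statement on $\RR$ is Theorem~\ref{thm:R}. For even $k$, \eqref{C}
fails by the proof of (i). For odd $k$ we have $J_0=0$, and $L$ differs from
$\tilde L=(\p^{m-k}+u)\p^k$ by a term of order zero. By
Lemma~\ref{lem:formal}(i) this term does not affect $J_1,\dots,J_{j-1}$. Since
$\tilde L=-\p^{-k}\tilde L^*\p^k$, these functionals vanish.
\end{proof}

\section{Appendix}
We prove Lemma~\ref{lem:V}. For a differential function $G$, let
$G'=\sum_kG_k[u]\p^k$ denote its linearization, so that $F'=L$. Then $G$ has
order $\leqslant p$ if and only if the operator $G'$ has order $\leqslant p$ for
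every $u$.

Write $L^{p/m}=\sum_{i\geqslant0}b_i\p^{p-i}$, so that $b_0=a^{p/m}$. Consider
the series whose $i$-th coefficient, counted from the top, is a differential
function of order $\leqslant m+i$ for every $i$. This class contains $L$ and is
closed under products. By the recursive construction of the root it contains
$L^{1/m}$. Hence $b_i$ has order $\leqslant m+i$, whatever $p$ is. Put
$$
A=\sum_{i=0}^{m-2}b_i\p^{p-i},\qquad V=Au .
$$
Since $2m-2\leqslant p-1$, the function $V$ has the required form. The series
$L^{p/m}$ commutes with $L$, and $L^{p/m}-A$ has order $\leqslant p-m+1$.
Therefore $[A,L]$ has order $\leqslant p$.

We have $V'=A+A_1$, where $A_1=\sum_i(\p^{p-i}u)\,b_i'$ is an operator of order
$\leqslant2m-2$. Define
$$
R=V'F-LV=AF+A_1F-LV,\qquad\tilde R=V'\cP u-\cP V .
$$
Both vanish at $u=0$, and \eqref{Veq} is the chain rule. For $\ep=0$ the chain
rule also applies to $H^s$-solutions with $s\geqslant p+n$, because $\p^pu$ is
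then Lipschitz in $t$ with values in $H^2$.

In $\tilde R$ the two terms containing $\p^{p+m+1}u$ cancel, so $\tilde R$ has
order $\leqslant p+m$. As for $R$, the function
$A_1F=\sum_i(b_i'F)\,\p^{p-i}u$ has order $\leqslant\max(p,3m-2)=p$. Finally,
$$
(AF-LV)'=[A,L]+\sum_i(\p^{p-i}F)\,b_i'-LA_1-\sum_k(\p^kV)\,a_k' .
$$
The four operators on the right have orders at most $p$, $2m-2$, $3m-2$ and $m$
respectively. Hence $R$ has order $\leqslant p$, which completes the proof.
\qed

\end{document}
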